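\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Dispersive flows outside a rough convex obstacle]{Bounded variation and transference for dispersive flows outside a rough convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K\subset\R^n$, $n\ge2$, be a convex body or a solid convex cone, with no assumption of smoothness or curvature. We prove that the Dirichlet Schr\"odinger flow outside $K$, pulled back by the free flow, has bounded $p$-variation in $L^2$ for every $p>2$. A corresponding statement holds for the wave and Klein-Gordon flows at each frequency. As a result, every free estimate from $L^2$ to $L^q_tY$ with $q>2$ transfers to the exterior of $K$, whatever the norm $Y$. In particular, the Klein-Gordon equation satisfies the global non-endpoint Strichartz estimates without loss.
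\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Ben-Artzi, Cacciafesta, de Suzzoni and Zhang \cite{BCSZ} proved that the Klein-Gordon flow on a cone with smooth closed cross section obeys the Euclidean Strichartz estimates. This paper treats a class of spaces in which conical singularities may be dense, and proves that all Euclidean space-time estimates with time exponent above $2$ persist there.

\subsection{The setting and motivations}

Let $K\subsetneq\R^n$ be closed and convex, and let $\Omega=\R^n\setminus K$. We write $H$ for the nonnegative Dirichlet Laplacian on $\Omega$ and $H_0=-\Delta$ for the free one. Functions on $\Omega$ are extended by zero. If $K$ is a cone, then $\Omega$ is a metric cone whose cross section has a rough boundary. In general, $\partial K$ may have flat pieces, edges, and a dense set of vertices.

\begin{definition}
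Let $0<\kappa\le1$. The set $K$ is $\kappa$-solid if either $B(y,\kappa R)\subset K\subset\overline B(y,R)$ for some $y$ and $R>0$, or $K$ contains a cone $\bigcup_{s>0}B(y+se,\kappa s)$ with $|e|=1$.
\end{definition}

A compact convex set or a convex cone is $\kappa$-solid for some $\kappa$ as soon as it has an interior point.

On cones with smooth closed cross section, Strichartz estimates are due to Ford \cite{Ford}, Blair, Ford and Marzuola \cite{BFM}, Zhang and Zheng \cite{ZZ1,ZZ2}, and \cite{BCSZ}. Baskin, Marzuola and Wunsch \cite{BMW} treated the exterior of non-trapping polygons in the plane. Outside a smooth obstacle with positive curvature, lossless estimates were obtained for the wave equation by Smith and Sogge \cite{SS1}, globally in time in \cite{SS2,Burq,Met}, and for the Schr\"odinger equation by Ivanovici \cite{Iv}. These results for smooth obstacles rest on the Melrose-Taylor parametrix. For general smooth non-trapping obstacles, the estimates of \cite{BGT,PV,BSS} have a loss or a restricted range.

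For a general convex set no parametrix is available. The pointwise dispersive estimate cannot serve as a starting point either, since Ivanovici and Lebeau \cite{IL} showed that it fails outside a ball when $n\ge4$. We start instead from the fact that a billiard ray hits a convex set at most once. Pulled back by the free motion, the state of a particle is therefore a step function of time with at most one jump. Our main theorem is a quantum counterpart of this fact.

\subsection{Bounded variation and its consequences}

We call $\phi\in C^\infty(\R;\R)$ a \emph{dispersion relation} if $\phi'>0$ and $\phi(\lambda)-\lambda$ has compact support. Constants depend on $\phi$ only through this support, $\inf\phi'$, and bounds on finitely many derivatives. Put
\[
W^\phi(t)=e^{it\phi(H_0)}e^{-it\phi(H)}:L^2(\Omega)\to L^2(\R^n).
\]

\begin{theorem}\label{thm:var}
Let $n\ge2$, let $K$ be $\kappa$-solid, let $\phi$ be a dispersion relation and let $p>2$. There is $C=C(n,\kappa,p,\phi)$ such that
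\begin{equation}\label{var}
\sum_{j=1}^N\big\|W^\phi(t_j)f-W^\phi(t_{j-1})f\big\|_{L^2(\R^n)}^p\le C\|f\|_{L^2(\Omega)}^p
\end{equation}
for every $N$ and all times with $t_j-t_{j-1}\ge1$. For the Schr\"odinger flow, $\phi(\lambda)=\lambda$, it holds for all $t_0<\dots<t_N$.
\end{theorem}

Fix $\chi\in C_c^\infty((1/8,8))$ with $\chi=1$ on $[1/4,4]$, and let $P_\lambda=\chi(\sqrt{H_0}/\lambda)$.

\begin{theorem}[Transference]\label{thm:tr}
Let $K$ be as above, let $2<q<\infty$, and let $\|\cdot\|_Y$ be any lower semicontinuous seminorm on $L^2(\R^n)$ with values in $[0,\infty]$. The following hold with $C=C(n,\kappa,q)$.

$\mathrm{(i)}$ If $\|e^{-itH_0}g\|_{L^q(\R;Y)}\le A\|g\|_{L^2}$ for all $g$, then
\[
\|e^{-itH}f\|_{L^q(\R;Y)}\le CA\|f\|_{L^2}.
\]

$\mathrm{(ii)}$ Let $m\ge0$ and $\lambda>0$, and suppose that $\|P_\lambda e^{-it\sqrt{m^2+H_0}}g\|_{L^q(\R;Y)}\le A\|g\|_{L^2}$ for all $g$. If $f=\one_{[\lambda/2,2\lambda]}(\sqrt H)f$ and $u=e^{-it\sqrt{m^2+H}}f$, then
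\begin{align*}
\|P_\lambda u\|_{L^q(\R;Y)}&\le CA\|f\|_{L^2},\\
\|(1-P_\lambda)u\|_{L^q(\R;L^2)}&\le C\big(\lambda^{-2}\sqrt{m^2+\lambda^2}\,\big)^{1/q}\|f\|_{L^2}.
\end{align*}
\end{theorem}

\begin{definition}
For $0\le\theta\le1$, we write $(q,r)\in\Lambda_{s,\theta}$ if $2<q\le\infty$, $2\le r<\infty$ and
\[
\frac2q\le(n-1+\theta)\Big(\frac12-\frac1r\Big),\qquad s=(n+\theta)\Big(\frac12-\frac1r\Big)-\frac1q .
\]
\end{definition}

\begin{theorem}\label{thm:KG}
Let $K$ be as above, and let $\partial_t^2u+Hu+u=F$ with data $(u_0,u_1)$. If $(q,r)\in\Lambda_{s,\theta}$ and, when $F\neq0$, $(\tilde q,\tilde r)\in\Lambda_{1-s,\tilde\theta}$, then
\begin{align*}
\|u\|_{L^q(\R;L^r(\Omega))}\ls{}&\|(1+H)^{\frac s2}u_0\|_{L^2}+\|(1+H)^{\frac{s-1}2}u_1\|_{L^2}\\
&+\|F\|_{L^{\tilde q'}(\R;L^{\tilde r'}(\Omega))}.
\end{align*}
The same holds for $\partial_t^2u+Hu=F$, with $\theta=\tilde\theta=0$ and $H$ in place of $1+H$. The constants depend only on $n$, $\kappa$ and the exponents.
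\end{theorem}

\begin{remark}
In Theorem \ref{thm:tr}, $Y$ need not be related to $K$ or invariant under any symmetry. Lebesgue and Lorentz norms are allowed, and so are weighted, mixed and angularly averaged norms, and traces of a frequency-localized function on a fractal measure. The constants do not see the curvature of $\partial K$ or, for a polytope, the number of faces. We know of no earlier statement of Theorem \ref{thm:var}, even for a ball.
\end{remark}

\begin{remark}
We do not reach the endpoints $p=2$ and $q=2$, and we do not remove the dependence on $\kappa$.
\end{remark}

We now describe the proof. The goal is to show that the increments of $W^\phi$ over disjoint intervals are almost orthogonal. Waves that leave $K$ quickly are handled by wave packets, so the difficulty lies with data in a thin layer around $K$.

For data near a single point of $K$, the pseudo-conformal identity gives decay, as in the work of Morawetz \cite{Mor} and Hayashi \cite{Hay} on star-shaped obstacles. But contributions from different points may add coherently. The main new step, Proposition \ref{prop:imp}, limits this interference. The components of $x+2it\nabla$ commute, and this imposes a curl equation on the operator that measures the impulse given by the wall. The equation lets us localize along directions in which $K$ is nearly flat. An induction on the set of relevant normals, in the spirit of quantitative stratification \cite{CN}, deals with the other directions.

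The passage to general $\phi$ is a quantitative form of the Birman-Kato invariance principle, and uses Kato's smoothing theory \cite{Kato}. The passage from variation to space-time estimates is due to Koch and Tataru \cite{KoT}.

Section \ref{sec:2} estimates the impulse, and Section \ref{sec:3} contains the wave packet arguments. Section \ref{sec:4} proves decay for the Schr\"odinger increments, and Section \ref{sec:5} extends it to every $\phi$. The theorems are proved in Section \ref{sec:6}.

\section{The impulse on the boundary}\label{sec:2}

In Sections \ref{sec:2}--\ref{sec:5} we assume that $\partial K$ is smooth and that $B(0,\kappa R)\subset K\subset\overline B(0,R)$. Implicit constants may depend on $n$, $\kappa$, $\phi$ and the exponents in the statement, but on nothing else about $K$. We may therefore rescale $K$ freely in statements about the Schr\"odinger flow. Complex conjugation reverses time. The letter $\gamma$ denotes an arbitrary number in $(0,1)$, and unlabelled norms are $L^2$ norms or operator norms.

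Let $\nu$ be the outer normal of $K$, let $\sigma$ be surface measure, and put
\[
d(x)=\dist(x,K),\qquad N_a=\{x\in\Omega:d(x)\le a\}.
\]
On $L^2(\R^n)$ define $U(t)=e^{-itH}\one_\Omega$, $U_0(t)=e^{-itH_0}$ and $W(t)=U_0(-t)U(t)$. For $I=[t,t']$ let $D_I=W(t')-W(t)$. Then $\|D_I\|\le2$ and
\begin{equation}\label{cov}
D_{I+s}=U_0(-s)D_IU(s).
\end{equation}

\subsection{Three identities}

Fix $t>0$. For $f\in C_c^\infty(\Omega)$, the solution $u(s)=U(s)f$ is smooth and rapidly decreasing on $\overline\Omega$. Define a measure on $\partial K$ by
\[
d\Pi_f=\Big(\int_0^t2s\,|\partial_\nu u(s,x)|^2\,ds\Big)d\sigma(x).
\]
With $J=x+2it\nabla=U_0(t)xU_0(-t)$, set
\[
Z_j=J_jU(t)-U(t)x_j=U_0(t)[x_j,W(t)],\qquad z_j=U(t)^*Z_j,
\]
and $\|Zf\|^2=\sum_j\|Z_jf\|^2$.

\begin{lemma}
In any orthonormal coordinates, and for every $y\in\R^n$,
\begin{gather}
\langle z_jf,f\rangle=-\int\nu_j\,d\Pi_f,\label{id1}\\
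\|Zf\|^2+2\int(x-y)\cdot\nu\,d\Pi_f=-2\re\sum_j\langle z_jf,(x_j-y_j)f\rangle.\label{id2}
\end{gather}
As forms on $C_c^\infty(\Omega)$,
\begin{equation}\label{id3}
[z_k,x_j]-[z_j,x_k]=Z_j^*Z_k-Z_k^*Z_j .
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts, with $u=0$ on $\partial K$, gives
\begin{gather*}
\partial_s\langle xu,u\rangle=2\langle-i\nabla u,u\rangle,\qquad
\partial_s\langle-i\nabla u,u\rangle=\int\nu|\partial_\nu u|^2d\sigma,\\
\partial_s\|(x-y)u\|^2=4\re\langle-i\nabla u,(x-y)u\rangle,\\
\partial_s\re\langle-i\nabla u,(x-y)u\rangle=2\|\nabla u\|^2+\int(x-y)\cdot\nu\,|\partial_\nu u|^2d\sigma .
\end{gather*}
The first line yields \eqref{id1}. The other two, with conservation of $\|\nabla u\|$, yield
\begin{equation}\label{pc}
\|(J-y)u(t)\|^2=\|(x-y)f\|^2-2\int(x-y)\cdot\nu\,d\Pi_f .
\end{equation}
Inserting $(J-y)u(t)=Zf+U(t)(x-y)f$ gives \eqref{id2}.

The zero extension of $u(t)$ lies in $H^1(\R^n)$, so $\langle J_jU(t)f,J_kU(t)g\rangle$ equals $\langle x_jW(t)f,x_kW(t)g\rangle$. Hence it is symmetric in $j$ and $k$. Expanding it shows that $Z_k^*Z_j+x_kz_j+z_kx_j$ is symmetric in $j$ and $k$, which is \eqref{id3}.
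\end{proof}

If $y\in K$, then $(x-y)\cdot\nu\ge0$ on $\partial K$, so \eqref{id2} gives $\|Zf\|\le2\|(x-y)f\|$. Also $x\cdot\nu\ge\kappa R$, so $\Pi_f(\partial K)\ls R^{-1}\|xf\|^2$. All the identities therefore extend by continuity to $f\in L^2(\Omega)$ with bounded support.

For a bounded measurable set $E\subset\Omega$, put
\[
\mu(E)=\sup_{f\in L^2(E),\,\|f\|=1}\Pi_f(\partial K),\qquad
z_j^E=\one_Ez_j\one_E,\qquad\zeta(E)=\max_j\|z_j^E\|.
\]
By \eqref{id1}, $z_j^E$ is self-adjoint and $\zeta\le\mu$. The function $\mu^{1/2}$ is subadditive. If $E\subset\overline B(y,\rho)$ with $y\in K$ and $\rho\le2R$, then for unit vectors $f\in L^2(E)$,
\begin{equation}\label{basic}
\|Zf\|^2+\int(x-y)\cdot\nu\,d\Pi_f\ls\rho\,\zeta(E),\qquad\mu(E)\ls\zeta(E)\ls\rho .
\end{equation}
The first bound is \eqref{id2}, and the last follows from $\|Zf\|\le 2\rho$. For the middle one, write
\[
\kappa R\,\Pi_f(\partial K)\le\int(x-y)\cdot\nu\,d\Pi_f+y\cdot\!\int\nu\,d\Pi_f\ls(\rho+R)\zeta(E).
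\]

\subsection{Data in a thin layer}

Fix a real $\beta\in C_c^\infty(B(0,1))$ with $\|\beta\|=1$. For a bounded operator $T$ and $s>0$, we use the IMS-type average
\begin{align*}
T^{(s)}&=s^{-n}\!\int\beta\Big(\frac{x-c}s\Big)T\beta\Big(\frac{x-c}s\Big)dc\\
&=(2\pi)^{-n}\!\int e^{i\xi\cdot x/s}Te^{-i\xi\cdot x/s}|\widehat\beta(\xi)|^2d\xi .
\end{align*}
The two formulas give, respectively,
\begin{equation}\label{ims}
\begin{gathered}
\|T^{(s)}\|\le\sup_c\|\one_{B(c,s)}T\one_{B(c,s)}\|,\\
\|T-T^{(s)}\|\ls s^{-1}\max_j\|[x_j,T]\|.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:imp}
Let $\rho\ge a>0$, and let $f$ be supported in the intersection of $N_a$ with a ball of radius $\rho$. If $a\le R$, then
\begin{equation}\label{imp}
\int_0^\infty s\,\|\partial_\nu U(s)f\|_{L^2(\partial K)}^2\,ds\ls a(\rho/a)^\gamma\|f\|^2 .
\end{equation}
For every $a>0$ and $t>0$,
\begin{equation}\label{col}
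\|[x_j,W(t)]f\|\ls a^{1/3}\rho^{2/3}\|f\|.
\end{equation}
\end{proposition}

\begin{proof}
If $a>R$, then \eqref{col} follows from $\|Zf\|\le2\|xf\|$. Otherwise, rescale so that $a=1\le R$, and let $E(y,\rho)=N_1\cap\overline B(y,\rho)$. The support of $f$ lies in $E(y,\min(3\rho,2R))$ for some $y\in K$. It suffices to prove, uniformly in $t$, that
\begin{equation}\label{goal}
\mu(E(y,\rho))\ls\rho^\gamma\qquad(y\in K,\ 1\le\rho\le2R).
\end{equation}
Indeed, this gives \eqref{imp} as $t\to\infty$. With $\gamma=1/3$ and \eqref{basic}, it gives \eqref{col}.

\smallskip\noindent\emph{Step 1: active normals.}
Let $\eps>0$ be small, to be chosen later. Cover the unit sphere by finitely many closed sets $\Sigma_i$ of diameter at most $\eps$. With $h(\nu)=\max_{x\in K}x\cdot\nu$, define
\[
g_i(x)=\min_{\nu\in\Sigma_i}\big(h(\nu)-x\cdot\nu\big),\qquad
\cA(y,\rho)=\{i:g_i(y)\le\rho/\eps\}.
\]
Each $g_i$ is $1$-Lipschitz, so
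\begin{equation}\label{mono}
\cA(y',\rho')\subset\cA(y,\rho)\quad\text{if }|y'-y|\le2\rho\text{ and }\rho'\le\rho/2 .
\end{equation}
Let $M_k$ be the supremum of $\rho^{-\gamma}\mu(E(y,\rho))$ over the pairs in \eqref{goal} with $\#\cA(y,\rho)\le k$, and let $M_{-1}=0$. By \eqref{basic}, $M_k$ is finite, and pairs with $\rho\le4\eps^{-2}$ contribute at most $C_\eps$.

Fix a pair with $\rho>4\eps^{-2}$ and $\#\cA\le k$, where $\cA=\cA(y,\rho)$. Split $E(y,\rho)$ into
\[
E_0=\{x\in E(y,\rho):g_i(x)\le\eps\rho\text{ for all }i\in\cA\}
\]
and its complement $E_1$. Let $\pi$ be the nearest point projection onto $K$.

\smallskip\noindent\emph{Step 2: on $E_1$ an index is lost.}
Let $\rho'=\eps^2\rho/2\ge2$. Cover $E_1$ by at most $C_\eps$ sets $E(\pi(x'),\rho')$ with $x'\in E_1$. For each such $x'$, some $i\in\cA$ satisfies $g_i(\pi(x'))>\eps\rho-1>\rho'/\eps$. By \eqref{mono}, $\cA(\pi(x'),\rho')$ is a proper subset of $\cA$. Therefore
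\begin{equation}\label{E1}
\mu(E_1)\le C_\eps M_{k-1}\rho^\gamma .
\end{equation}

\smallskip\noindent\emph{Step 3: on $E_0$ the commutators are small.}
In this step the constants do not depend on $\eps$. Assume $E_0\ne\emptyset$ and write $\mu_0=\mu(E_0)$. Call a unit vector \emph{active} if it lies in some $\Sigma_i$ with $i\in\cA$.

Let $x,x'\in E_0$ and $i\in\cA$, and let $\nu_x\in\Sigma_i$ attain $g_i(x)$. Since $x'\cdot\nu_x\le h(\nu_x)+1$, we have $(x'-x)\cdot\nu_x\le2\eps\rho$. Using the diameter of $\Sigma_i$ and exchanging $x$ and $x'$, we obtain
\[
|(x-x')\cdot\nu|\le4\eps\rho\quad\text{for all active }\nu .
\]
Let $S$ be the closed convex hull of $E_0-E_0$. By John's theorem, there are an orthonormal basis $(e_j)$ and numbers $\alpha_j\ge0$ such that $\alpha_je_j\in S$ and $|v\cdot e_j|\le\sqrt n\,\alpha_j$ for all $v\in S$. We work in this basis. Call $j$ \emph{long} if $\alpha_j\ge\sqrt\eps\rho$, and \emph{short} otherwise.

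If $j$ is long, then $|\nu_j|\le4\sqrt\eps$ for active $\nu$. At a boundary point whose normal is not active, $(x-y)\cdot\nu=h(\nu)-y\cdot\nu>\rho/\eps$. By \eqref{basic}, these points have $\Pi_f$-measure $O(\eps\mu_0)$ for unit vectors $f\in L^2(E_0)$. Thus \eqref{id1} gives
\begin{equation}\label{long}
\|z_j^{E_0}\|\ls\sqrt\eps\,\mu_0\qquad(j\text{ long}).
\end{equation}

Choose $y^*\in\pi(E_0)$. On $E_0$ we have $|x_j-y^*_j|\ls\sqrt\eps\rho$ for short $j$, and $|x_j-y_j^*|\ls\rho$ for long $j$. So \eqref{id2} at $y^*$, together with \eqref{long}, yields
\begin{equation}\label{colsmall}
\|Z\one_{E_0}\|^2\ls\sqrt\eps\,\rho\mu_0 .
\end{equation}
We claim that $\|[x_j,z_l^{E_0}]\|\ls\sqrt\eps\,\rho\mu_0$ for all $j$ and $l$. For short $j$, this follows from the size of $x_j-y_j^*$. For long $j$, it follows from the curl identity \eqref{id3}, since
\[
\|[x_j,z_l^{E_0}]\|\le2\rho\|z_j^{E_0}\|+2\|Z\one_{E_0}\|^2,
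\]
and we may apply \eqref{long} and \eqref{colsmall}.

Now use \eqref{ims} with $s=\eps^{1/4}\rho$. A nonempty set $E_0\cap B(c,s)$ lies in $E(\pi(x'),3s)$ for some $x'\in E_0$, and \eqref{mono} applies to this pair. Hence
\[
\mu_0\ls\zeta(E_0)\ls M_k(\eps^{1/4}\rho)^\gamma+\eps^{1/4}\mu_0 .
\]
For small $\eps$, the last term is absorbed on the left.

\smallskip\noindent\emph{Step 4: induction.}
Combining this with \eqref{E1} gives
\[
M_k\le C\eps^{\gamma/4}M_k+C_\eps M_{k-1}+C_\eps ,
\]
with $C$ independent of $\eps$. Choose $\eps$ so that $C\eps^{\gamma/4}\le1/2$. Since $k$ is at most the number of sets $\Sigma_i$, induction on $k$ proves \eqref{goal}.
\end{proof}

\begin{corollary}\label{cor:ql}
For $t>0$, $s\ge a$ and $\xi\in\R^n$,
\begin{gather*}
\|(W(t)-W(t)^{(s)})\one_{N_a}\|\ls(a/s)^{1/3},\\
\|[e^{i\xi\cdot x},W(t)]\one_{N_a}\|\ls(a|\xi|)^{1/3}.
\end{gather*}
\end{corollary}

\begin{proof}
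Let $T=W(t)\one_{N_a}$. The operator $T^{(2s)}-T^{(s)}$ enlarges supports by at most $4s$. Its norm is therefore controlled by its norm on functions supported in balls of radius $s$, which is $O((a/s)^{1/3})$ by \eqref{ims} and \eqref{col}. Since $T^{(s)}\to T$ strongly as $s\to\infty$, dyadic summation gives the first bound.

For the second bound we may assume that $s=1/|\xi|\ge a$. Replace $T$ by $T^{(s)}$, and estimate $[e^{i\xi\cdot x},T^{(s)}]$ on balls of radius $s$ in the same way.
\end{proof}

\section{Wave packets and a trace estimate}\label{sec:3}

In this section we use convexity along free rays. For $\omega=(x,\xi)\in\R^{2n}$, the function $\delta_\omega(t)=d(x+2t\xi)$ is convex. For a window $g(t,y)$, define
\[
S_g(t)F(y)=(2\pi)^{-n/2}\int e^{i(\xi\cdot y-t|\xi|^2)}g(t,y-x-2t\xi)F(x,\xi)\,dx\,d\xi .
\]
Plancherel's theorem and Galilean invariance give
\begin{equation}\label{gabor}
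S_g(t)S_g(t)^*=\|g(t)\|^2\,\mathrm{Id},\qquad
(i\partial_t+\Delta)S_gF=S_{(i\partial_t+\Delta)g}F .
\end{equation}

\subsection{Traces of free waves}

\begin{lemma}\label{lem:trace}
For every interval $I$,
\[
\int_I\|U_0(t)v\|_{L^2(\partial K)}^2dt\ls|I|^{1/2}\|v\|^2 .
\]
Consequently, for $f$ with bounded support,
\begin{equation}\label{Dtrace}
\|D_If\|^2\ls|I|^{1/2}\int_I\|\partial_\nu U(t)f\|_{L^2(\partial K)}^2dt .
\end{equation}
\end{lemma}

\begin{proof}
By Green's formula, $\partial_t\langle U(t)f,U_0(t)v\rangle=-i\int\partial_\nu U(t)f\,\overline{U_0(t)v}\,d\sigma$. So \eqref{Dtrace} follows from the first claim by duality.

Let $\sigma_\eps$ be the average of the translates of $\sigma$ over $B(0,\eps)$. By convexity, its density is $O(1/\eps)$. Let $\Theta(\ell)$ be the best constant in
\[
\int_0^\ell\!\!\int|U_0(t)v|^2d\sigma_\eps\,dt\le\Theta(\ell)\,\ell^{1/2}\|v\|^2 .
\]
Then $\Theta(\ell)\ls1$ for $\ell\le\eps^2$. We claim that, for $\ell>\eps^2$ and $1/\tau\in\mathbb N$,
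\begin{equation}\label{rec}
\Theta(\ell)\le C_\tau+C\tau^{1/2}\Theta(\tau\ell).
\end{equation}
With $\tau$ small and fixed, this bounds $\Theta$ uniformly, and the lemma follows as $\eps\to0$.

To prove \eqref{rec}, rescale so that $\ell=1$ and $\eps<1$. Take a time-independent window $g\in C_c^\infty(B(0,1))$ with $\|g\|=1$. Then $U_0(t)v=S_g(t)c(t)$, where $c(t)=S_g(t)^*U_0(t)v$ satisfies $\|c\|+\|\partial_tc\|\ls\|v\|$. By Minkowski's inequality, it suffices to estimate $S_g(t)F$ for a fixed $F$.

Divide $[0,1]$ into intervals $I_i$ of length $\tau$, with concentric triples $3I_i$. During $I_i$, only those $\omega$ with $\min_{I_i}\delta_\omega\le2$ contribute on the support of $\sigma_\eps$. Call such an $\omega$ \emph{persistent} if $\delta_\omega\le2$ on all of $3I_i$, and \emph{transient} otherwise.

The set $\{t:\delta_\omega(t)\le2\}$ is an interval, so each $\omega$ is transient for at most eight indices $i$. Let $F_i$ be the transient part of $F$ on $I_i$. By \eqref{gabor} and Duhamel's formula, it contributes at most $C\tau^{1/2}\Theta(\tau)\|F_i\|^2$. Summing in $i$ gives the last term of \eqref{rec}.

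For the persistent part, fix $t\in I_i$ and cover $\partial K$ by balls $B(y,1)$ with $1$-separated centres. Split $\partial K\cap B(y,1)$ into $O(1)$ pieces, on each of which $\nu$ stays within $1/2$ of one of its values $e=\nu(y')$. Each piece is a graph over a subset of $e^\perp$ with bounded area factor. Hence the integral of $|w|^2$ over the piece, or over a translate of it by at most $1$, is bounded by
\[
C\int_{B(y,3)}\big(|w|^2+|\partial_ew|^2\big).
\]
Only packets with $|x+2t\xi-y|\le4$ meet $B(y,3)$. For a persistent packet of this kind,
\[
e\cdot(x+2(t\pm\tau)\xi)\le e\cdot y'+2,\qquad e\cdot(x+2t\xi)\ge e\cdot y'-5,
\]
so $|e\cdot\xi|\le4/\tau$. Thus $\partial_e$ costs only a factor $C/\tau$. Summing in $y$ by \eqref{gabor} gives $C_\tau\|F\|^2$.
\end{proof}

\subsection{Waves that avoid the obstacle}

From now on, $g=c_n(1+it)^{-n/2}e^{-|y|^2/4(1+it)}$ is the normalized free Gaussian and $S=S_g(0)$. Thus $SS^*=\mathrm{Id}$ and $U_0(t)S=S_g(t)$.

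\begin{lemma}\label{lem:free}
Let $M\ge1$ and $k\ge1$, and let $I$ be an interval containing $0$. Suppose that $\delta_\omega(t)\ge M(1+|t|)$ for all $t\in I$ and all $\omega$ with $F(\omega)\ne0$. Then for $t\in I$,
\[
\|W(t)SF-SF\|+\|\one_{\{d<M(1+|t|)/2\}}U(t)SF\|\ls M^{-k}\|F\|.
\]
If instead $\delta_\omega(0)\le b$ whenever $F(\omega)\neq0$, then $\|\one_{\{d>b+M\}}SF\|\ls M^{-k}\|F\|$.
\end{lemma}

\begin{proof}
Let $\eta=\eta_0(y/M\langle t\rangle)$, where $\eta_0\in C_c^\infty(B(0,1/2))$ equals $1$ near $0$. Then $\|g-\eta g\|\ls M^{-k}$. A direct computation gives
\[
(i\partial_t+\Delta)(\eta g)=\big(\Delta\eta-\langle t\rangle^{-2}y\cdot\nabla\eta\big)g,
\]
and this has norm $O(M^{-k}\langle t\rangle^{-2})$.

For $t\in I$, the function $S_{\eta g}(t)F$ vanishes where $d<M(1+|t|)/2$. By \eqref{gabor}, it solves the Dirichlet problem up to an error $O(M^{-k}\|F\|)$ in $L^1_tL^2$. It is therefore within $O(M^{-k}\|F\|)$ of both $U(t)SF$ and $U_0(t)SF$. The last assertion follows from the support of $S_{\eta g}(0)F$.
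\end{proof}

\begin{lemma}\label{lem:split}
Let $I\subset[-1,0]$, $M\ge1$, $k\geq 1$ and $\|v\|=1$. Then $D_I^*v=f_1+f_2$, where $f_1$ is supported in $N_{4M}$, $\|f_1\|\le2$, and
\[
\|D_{I'}f_2\|+\|\one_{\{d<M(1+t)/2\}}U(t)f_2\|\ls M^{-k}
\]
for all $I'\subset[0,\infty)$ and $t\ge0$.
\end{lemma}

\begin{proof}
Let $f=D_I^*v$, so that $f=\one_\Omega SS^*f$. Let $\mathcal F$ be the set of $\omega$ with $\delta_\omega\ge2M$ on $[-1,0]$. Lemma \ref{lem:free} gives $\|D_IS\one_{\mathcal F}\|\ls M^{-k}$, and hence $\|\one_{\mathcal F}S^*f\|\ls M^{-k}$.

If $\omega\notin\mathcal F$ and $\delta_\omega(0)\ge3M$, convexity gives $\delta_\omega(t)\ge M(1+t)$ for $t\ge0$, and Lemma \ref{lem:free} applies on $[0,\infty)$. The remaining $\omega$ have $\delta_\omega(0)<3M$. Let $f_1$ be the restriction of their contribution to $N_{4M}$, and use the last assertion of Lemma \ref{lem:free}.
\end{proof}

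\section{Decay estimates for the Schr\"odinger increments}\label{sec:4}

In this section we prove two estimates. The first is averaged in time and has an arbitrarily small loss. The second has a weaker rate, but it applies to intervals of unrelated lengths.

We begin with a consequence of \eqref{pc} for scales larger than the obstacle. Let $f$ be a unit vector supported in $B(0,Ca)$, let $u=U(t)f$, and let $\tilde u=e^{-i|x|^2/4t}u$. Then $\|\nabla\tilde u\|=\|Ju\|/2t\ls a/t$. Since $n\ge2$, the H\"older and Sobolev inequalities give
\begin{equation}\label{small}
\|u\|_{L^2(B(0,b))}\ls(ab/t)^{\alpha}\qquad(0\le\alpha<1).
\end{equation}

\subsection{The averaged estimate}

\begin{lemma}\label{lem:layer}
Let $a\ge1$, $\Lambda\in\mathbb N$ and $I\subset[-1,0]$. If $f$ is supported in $N_a$, then
\[
\sum_{\Lambda<j\le2\Lambda}\|D_{I+j}f\|^2\ls a^4\Lambda^{-1+\gamma}\|f\|^2 .
\]
\end{lemma}

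\begin{proof}
Suppose first that $a\ge R$. Take a cutoff $\eta$ at scale $a$, equal to $1$ on $B(0,2a)$ and supported in $B(0,3a)$. For $t\in[\Lambda,2\Lambda]$, the discussion above bounds the $H^1(B(0,3a))$ norm of $u=U(t)f$ by $C(a^2/\Lambda)^{1-\gamma/2}\|f\|$. The function $(1-\eta)u$ solves the free equation with source $-[\Delta,\eta]u$. So $\|D_{I+j}f\|$ obeys the same bound, and we sum the squares.

Now suppose that $a<R$, and let $Tf=(D_{I+j}\one_{N_a}f)_{\Lambda<j\le2\Lambda}$. Take $s=a\Lambda^3$. Corollary \ref{cor:ql} gives
\[
\|T-T^{(s)}\|^2\ls\Lambda(a/s)^{2/3}=\Lambda^{-1}.
\]
By \eqref{ims}, \eqref{Dtrace}, and \eqref{imp} with exponent $\gamma/3$, we also have $\|T^{(s)}\|^2\ls a\Lambda^{-1+\gamma}$.
\end{proof}

For operators $T_j$, the best constant in $\sum_j\|T_jf\|^2\le C\|f\|^2$ is the norm of the Gram matrix $(T_jT_k^*)$. We use this repeatedly.

\begin{proposition}\label{prop:kato}
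If $I\subset[-\rho,\rho]$ and $L\ge\rho$, then
\[
\int_0^L\|D_IU(t)f\|^2dt\ls\rho\,(L/\rho)^\gamma\|f\|^2 .
\]
\end{proposition}

\begin{proof}
By scaling and \eqref{cov}, we may assume that $I\subset[-1,0]$ and $\rho=1$. Apply Lemma \ref{lem:split} with $M=\Lambda^{\gamma/8}$ and $k$ large, and then Lemma \ref{lem:layer} with exponent $\gamma/2$. We obtain
\[
\sum_{\Lambda<j\le2\Lambda}\|D_{I+j}D_I^*v\|^2\ls\Lambda^{-1+\gamma}\|v\|^2 .
\]
By \eqref{cov}, this bounds each column of the band $\Lambda<j-k\le2\Lambda$ of the matrix $(D_{I+j}D_{I+k}^*)$. Each row of the band has at most $\Lambda$ entries, so by Cauchy-Schwarz the band has norm $O(\Lambda^{\gamma/2})$.

Summing over dyadic $\Lambda\le L$ and using self-adjointness gives
\[
\sum_{0\le j\le L}\|D_{I+j}f\|^2\ls L^\gamma\|f\|^2 .
\]
Replace $f$ by $U(\tau)f$ and integrate over $\tau\in[0,1]$.
\end{proof}

\subsection{The fixed-time estimate}

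\begin{lemma}\label{lem:ll}
For $a,b,t>0$, we have $\|\one_{N_b}U(t)\one_{N_a}\|\ls(ab/t)^{1/3}$.
\end{lemma}

\begin{proof}
By duality and time reversal, we may assume that $b\le a$. If $b\ge\kappa R$, the claim follows from \eqref{small}. So let $b<\kappa R$, and let $f$ be a unit vector supported in $N_a$.

By Galilean invariance, $U_0(t)e^{-i\xi\cdot x}W(t)e^{i\xi\cdot x}f$ vanishes on $K-2t\xi$. By Corollary \ref{cor:ql}, it differs from $U(t)f$ by $O((a|\xi|)^{1/3})$. Therefore
\[
\|\one_{K+v}U(t)f\|\ls(a|v|/t)^{1/3}\qquad(v\in\R^n).
\]

It remains to cover $N_b$ by $O(1)$ translates $K+v$ with $|v|\ls b$. Put $s=b/\kappa R<1$, so that $N_b\subset(1+s)K$. Choose a $\kappa R/2$-net $\{y_i\}$ of $K$ with $O(1)$ points. If $y\in K$ and $|y-y_i|\le\kappa R/2$, then
\[
(1+s)y-2sy_i=(1-s)y+s\cdot2(y-y_i)\in K .
\]
So the vectors $v=2sy_i$ suffice.
\end{proof}

If $f$ has bounded support and $I\subset[T,2T]$, then \eqref{Dtrace} and \eqref{pc} give $\|D_If\|\le C_fT^{-1/4}$. Hence $W(t)$ has a strong limit $W(\infty)$, which intertwines $H$ and $H_0$. We may thus allow $\infty$ as an endpoint of $I$ in $D_I$.

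\begin{proposition}\label{prop:P}
Let $A\ge1$ and $0<\ell\le T$. There is a contraction $Q:L^2(\R^n)\to L^2(\R^{2n})$ such that
\begin{align}
\|D_{I'}v\|&\le2\|Qv\|+C_A(\ell/T)^{1/12}\|v\|,&&I'\subset[0,\infty],\label{P1}\\
\|QU(s)D_I^*\|&\le C_A(\ell/T)^{1/12},&&I\subset[-\ell,\ell],\ \ T/A\le s\le AT.\label{P2}
\end{align}
\end{proposition}

\begin{proof}
Rescale so that $T=1$. We may assume that $\ell$ is small in terms of $A$. Put $M=\ell^{-1/8}$ and
\[
\mathcal B=\{\omega:\delta_\omega(t)<M(1+t)\text{ for some }t\ge0\},\qquad Q=\one_{\mathcal B}S^* .
\]
Then \eqref{P1} follows from Lemma \ref{lem:free} applied to the complement of $\mathcal B$.

Let $\mathcal B'$ be the part of $\mathcal B$ where $\delta_\omega(0)\ge(2A+4)M$. For $\omega\in\mathcal B'$, some chord of $\delta_\omega$ from $0$ to a positive time has slope less than $M$. By convexity,
\[
\delta_\omega(t)\ge\delta_\omega(0)-M|t|\ge M(1+|t|)\qquad(-A-1\le t\le0).
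\]
Lemma \ref{lem:free} and \eqref{cov} now give
\[
\|\one_{\mathcal B'}S^*U(s)D_I^*\|=\|D_{I-s}S\one_{\mathcal B'}\|\ls M^{-1}.
\]

By the last assertion of Lemma \ref{lem:free}, the contribution of $\mathcal B\setminus\mathcal B'$ is at most
\[
\|\one_{N_b}U(s-\ell)D_{I-\ell}^*\|+O(M^{-1}),\qquad b=(2A+5)M .
\]
Apply Lemma \ref{lem:split}, rescaled, to $I-\ell\subset[-2\ell,0]$. Up to $O(M^{-1})$, the wave $U(s-\ell)f_2$ lives where $d\gtrsim_AM\ell^{-1/2}$, which is outside $N_b$. The function $f_1$ is supported in $N_a$ with $a\ls M\ell^{1/2}$. By Lemma \ref{lem:ll}, it contributes $O((M^2\ell^{1/2})^{1/3})=O(\ell^{1/12})$.
\end{proof}

\section{General dispersion relations}\label{sec:5}

In this section the geometry enters only through Propositions \ref{prop:kato} and \ref{prop:P}. Write $U^\phi(t)=e^{-it\phi(H)}\one_\Omega$ and $U_0^\phi(t)=e^{-it\phi(H_0)}$, and let $D_I^\phi$ be the increment of $W^\phi$ over $I$. The analogue of \eqref{cov} holds for $D^\phi_I$.

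\subsection{Changing the flow}

\begin{lemma}\label{lem:katophi}
Proposition \ref{prop:kato} holds with $U^\phi$ in place of $U$.
\end{lemma}

\begin{proof}
Let $f$ have $H$-spectrum in $[E,E+1/L]$. Then $f=L^{-1}\int_0^Le^{itE}U(t)f'dt$ for some $f'$ with $\|f'\|\le2\|f\|$. So Proposition \ref{prop:kato} gives
\[
\|D_I\one_{[E,E+1/L]}(H)\|^2\ls(\rho/L)^{1-\gamma}.
\]
Since $\inf\phi'>0$, the same bound holds with $\phi(H)$ in place of $H$.

Choose a Schwartz function $\vartheta$ with $|\vartheta|\ge1$ on $[0,1]$ and $\widehat\vartheta$ supported in $[0,1]$. By Plancherel's theorem in $t$, for every $f$,
\begin{align*}
\int_0^L\|D_IU^\phi(t)f\|^2dt&\ls L^2\int\big\|D_I\widehat\vartheta\big(L(\phi(H)-E)\big)f\big\|^2dE\\
&\ls L(\rho/L)^{1-\gamma}\|f\|^2.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:decphi}
If $T\ge1$, $I\subset[-\ell,\ell]$ and $I'\subset[-\ell,\infty]$, then
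\[
\|D_{I'}U^\phi(T)D_I^*\|\ls(\ell/T)^{1/12}+T^{-2}.
\]
\end{lemma}

\begin{proof}
Translating both intervals by \eqref{cov} and doubling $\ell$, we may assume that $I'\subset[0,\infty]$. We may also assume that $\ell\le T$. Write $U^\phi(T)=\int U(s')\,dm_T(s')$, where $m_T$ is the Dirac mass at $T$ plus the Schwartz function
\[
\frac1{2\pi}\int e^{is'\lambda}\big(e^{-iT\phi(\lambda)}-e^{-iT\lambda}\big)d\lambda .
\]
Choose $A$ with $6/A\le\phi'\le A/2$. For $s'\notin[3T/A,AT]$, we have $|s'-T\phi'|\gtrsim|s'|+T$. Integrate each exponential by parts over an interval containing the support of $\phi(\lambda)-\lambda$. The boundary terms cancel, and two further integrations give the bound $O((|s'|+T)^{-3})$. So $m_T$ has total variation $O(T^{-2})$ outside $[3T/A,AT]$.

Take $Q$ from Proposition \ref{prop:P}. For a unit vector $v$, put
\[
w=U^\phi(T)D_I^*v,\qquad y(s)=\one_{[T/A,AT]}(s)\,QU(s)D_I^*v .
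\]
For $s\in[T/A,2T/A]$,
\[
QU(-s)w=\int y(s'-s)\,dm_T(s')+O(T^{-2}).
\]
Since $|\widehat{m_T}|=1$, the integral has $L^2_s$ norm equal to $\|y\|_{L^2}$. By \eqref{P2}, this is $O(T^{1/2}(\ell/T)^{1/12})$. Hence some $s$ in this range satisfies $\|QU(-s)w\|\ls(\ell/T)^{1/12}+T^{-2}$. Finally, $\|D_{I'}w\|=\|D_{I'+s}U(-s)w\|$, and \eqref{P1} applies.
\end{proof}

\subsection{Changing the increments}

We say that an operator has \emph{scale $\rho$} if it is an integral of operators $VD_IU(b)$, with $V$ unitary, $I\subset[-\rho,\rho]$ and $b\in\R$, against a complex measure $m$ with $\int(1+|b|)\,d|m|\ls1$.

Fix $\psi\in C_c^\infty((-1,1))$ with $\int\psi=1$, and let
\[
W_\rho=\int\psi(s)W(\rho s)\,ds,\qquad W_\rho^\phi(t)=U_0^\phi(-t)W_\rho U^\phi(t).
\]
We claim that there are operators $X_\rho$ and $Y_\rho$ of scale $\rho$ such that
\begin{equation}\label{rep}
\begin{aligned}
W^\phi(t)-W^\phi_\rho(t)&=U_0^\phi(-t)X_\rho U^\phi(t),\\
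\rho\,\partial_tW_\rho^\phi(t)&=U_0^\phi(-t)Y_\rho U^\phi(t).
\end{aligned}
\end{equation}
For the first identity, take $X_\rho=W(0)-W_\rho$. For the second, differentiate $U_0(-t)W_\rho U(t)=\int\psi(s-t/\rho)W(\rho s)\,ds$ at $t=0$. This gives
\[
i\rho(H_0W_\rho-W_\rho H)=G:=-\int\psi'(s)\big(W(\rho s)-W(0)\big)ds .
\]
It follows that
\[
\rho\big(e^{isH_0}W_\rho-W_\rho e^{isH}\big)=\int_0^se^{ibH_0}Ge^{i(s-b)H}db .
\]
The function $\phi(\lambda)-\lambda$ is the Fourier transform of a Schwartz function. Hence $Y_\rho=i\rho(\phi(H_0)W_\rho-W_\rho\phi(H))$ has scale $\rho$, as claimed.

\begin{proposition}\label{prop:far}
If $I$ and $I'$ are disjoint intervals of length at least $1$, then
\[
\|D_{I'}^\phi(D_I^\phi)^*\|\ls\Big(\frac{\min(|I|,|I'|)}{\dist(I,I')}\Big)^{1/12}.
\]
\end{proposition}

\begin{proof}
By taking adjoints, reversing time and translating, we may assume that $I=[0,\ell]$ is the shorter interval and that $I'$ lies to its right, at distance $T\ge\ell$. The intertwining property gives
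\[
W^\phi(t)-W(\infty)=-U_0^\phi(-t)D_{[0,\infty]}U^\phi(t).
\]
Use this at both endpoints of $I'$, and expand $D_I^\phi$ by \eqref{rep} with $\rho=\ell$. By \eqref{cov}, it remains to integrate the quantities
\[
\|D_{[0,\infty]}U^\phi(t-\tau)D_{I''+b}^*\|,\qquad t\in I',\ \tau\in I,\ I''\subset[-\ell,\ell],
\]
against a measure for which $1+|b|$ has bounded integral. By Lemma \ref{lem:decphi}, each is $O(((\ell+|b|)/T)^{1/12})$.
\end{proof}

\begin{proposition}\label{prop:cluster}
Let $N\ge2$ and $\ell\ge1$. Consider at most $N$ non-overlapping intervals $I_j$ with lengths in $[\ell,2\ell)$, all inside an interval of length $3N^{13}\ell$. Then
\[
\sum_j\|D_{I_j}^\phi f\|^2\ls N^\gamma\|f\|^2 .
\]
\end{proposition}

\begin{proof}
Let $\|f\|=1$. Put $\rho_k=2^{-k}\ell$ for $0\le k\le k_0$, where $2^{k_0}\sim N^{12}$, and let $w_k=W_{\rho_k}^\phi f$. Decompose
\[
W^\phi f=w_0+\sum_{k=1}^{k_0}(w_k-w_{k-1})+(W^\phi f-w_{k_0}).
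\]
The integrals below run over the enclosing interval, enlarged by $\ell$ on each side. Its length is $O(N^{25}\rho_k)$ for every $k$. By \eqref{rep} and Lemma \ref{lem:katophi},
\[
\rho_k\int\|w_k'\|^2dt+\rho_k^{-1}\int\|W^\phi f-w_k\|^2dt\ls N^{\gamma/2}.
\]
By Cauchy-Schwarz, the squared increments of $w_0$ sum to $O(N^{\gamma/2})$.

Let $(t_j)$ be the sequence of left endpoints, or that of right endpoints, in increasing order. It is $\ell$-separated. For $v=w_k-w_{k-1}$, the one-dimensional Sobolev inequality gives
\[
\sum_j\|v(t_j)\|^2\ls\rho_k^{-1}\int\|v\|^2dt+\rho_k\int\|v'\|^2dt\ls N^{\gamma/2}.
\]

For the last term of the decomposition, let $I\subset[-\rho_{k_0},\rho_{k_0}]$. By Lemma \ref{lem:decphi}, the operators $D_IU^\phi(t_j)$ have a Gram matrix with entries $O(N^{-1}+\langle j-j'\rangle^{-2})$. This matrix is bounded, so $\sum_j\|X_{\rho_{k_0}}U^\phi(t_j)f\|^2\ls1$.

There are $O(\log N)$ terms in the decomposition, and the claim follows.
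\end{proof}

\section{The proofs of the main theorems}\label{sec:6}

\subsection{The proof of Theorem \ref{thm:var}}

First let $K$ be as in Section \ref{sec:2}. We show that any $N\ge2$ non-overlapping intervals of length at least $1$ satisfy
\begin{equation}\label{N}
\sum_{j=1}^N\|D_{I_j}^\phi f\|^2\ls N^\gamma\|f\|^2 .
\end{equation}

Say that $I$ has level $k$ if $2^k\le|I|<2^{k+1}$. Choose an integer $k_1\ls\log N$ with $2^{k_1-1}\ge N^{12}$, and sort the intervals by level modulo $k_1$. Within one class, intervals of different levels have lengths differing by a factor greater than $N^{12}$.

Join two such intervals if their distance is less than $N^{12}$ times the shorter length. Each interval is joined to at most two longer ones, one on each side. Going from the longest to the shortest, we can colour the class with three colours so that joined intervals have different colours.

Fix a class and a colour. Divide the intervals of each level $k$ into clusters by cutting at the gaps of length at least $N^{12}2^k$. By Proposition \ref{prop:far}, the Gram entries between different clusters are $O(1/N)$, whether or not the levels agree. These entries form a matrix of norm $O(1)$. The remaining matrix is block diagonal, and each block has norm $O(N^{\gamma/2})$ by Proposition \ref{prop:cluster}. Summing over the $O(\log N)$ classes and colours proves \eqref{N}.

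Apply \eqref{N} to the $N$ largest increments in a given partition. The $N$-th largest is then $O(N^{-(1-\gamma)/2}\|f\|)$. Choosing $\gamma$ with $p(1-\gamma)>2$ gives \eqref{var}. When $\phi(\lambda)=\lambda$, rescaling removes the restriction on the lengths.

It remains to remove the extra assumptions on $K$. A compact $\kappa$-solid set is a decreasing intersection of smooth $\kappa/2$-solid convex bodies. A set containing a cone as in the definition is the increasing union of the $\kappa/3$-solid bodies $K\cap\overline B(y,k)$.

In both cases the Dirichlet forms converge monotonically to that of $\Omega$. In the second case this uses that $\partial K$ is locally Lipschitz, so that an $H^1(\R^n)$ function vanishing almost everywhere on $K$ lies in $H_0^1(\Omega)$. Monotone convergence of forms implies strong convergence of the resolvents, extended by zero \cite{Sim}. Hence $W^\phi(t)f$ converges for each $t$ and each $f\in L^2(\Omega)$, and \eqref{var} passes to the limit. \qed

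\subsection{The proof of Theorem \ref{thm:tr}}

Fix $2<p<q$ and $\|f\|=1$. We use the embedding $V^p\subset U^q$ of \cite{KoT,HHK}, in the following form. Let $w$ be a right-continuous $L^2$-valued function on a bounded interval, with supremum and $p$-variation at most $1$. Then $w=\sum_kc_kw_k$ with $\sum_k|c_k|\ls1$, where each $w_k$ is a step function whose values $g_j$ satisfy $\sum_j\|g_j\|^q\le1$.

Under the hypothesis of (i), each such step function satisfies
\[
\|U_0(t)w_k(t)\|_{L^q_tY}^q\le A^q\sum_j\|g_j\|^q\le A^q .
\]
Since $U(t)f=U_0(t)W(t)f$, part (i) follows from Theorem \ref{thm:var}.

For (ii), rescale so that $\lambda=1$, and continue to denote the mass by $m$. Measure time in units of $\sqrt{m^2+1}$. Up to a scalar phase, the flow is then $U^\phi$, where
\[
\phi(E)=\sqrt{m^2+1}\,\big(\sqrt{m^2+E}-m\big)\qquad(1/64\le E\le64).
\]
This function extends to a dispersion relation with bounds independent of $m\ge0$. Let $w=W^\phi f$, and let $A$ now denote the rescaled constant.

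The free wave $P_1U_0^\phi(t)g$ has bounded time frequency, so it equals its convolution with a fixed Schwartz function. Therefore
\[
\sum_{k\in\Z}\|P_1U_0^\phi(\tau+k)g\|_Y^q\ls A^q\|g\|^q\qquad(0\le\tau\le1).
\]
The argument for (i), applied to the sequence $w(\tau+k)$, gives $\sum_k\|P_1u(\tau+k)\|_Y^q\ls A^q$. Integrating in $\tau$ proves the first bound.

For the second bound, \eqref{var} gives $\|w(\cdot+h)-w\|_{L^q_tL^2}\ls|h|^{1/q}$ when $|h|\ge1$. Writing $h=(h+2)-2$ gives the bound $O(1)$ when $|h|<1$. The time frequencies of $(1-P_1)w$ are bounded away from zero. So there is a Schwartz function $\vartheta$ of integral $1$ with $(1-P_1)\,\vartheta*w=0$. Hence
\[
\|(1-P_1)u\|_{L^q_tL^2}\ls\|w-\vartheta*w\|_{L^q_tL^2}\ls1 .
\]
Undoing the scaling completes the proof. \qed

\subsection{The proof of Theorem \ref{thm:KG}}

The heat kernel of $H$ is dominated by the free one. Hence $\chi(\sqrt H/\lambda)$ is bounded on $L^r(\Omega)$, it maps $L^2$ to $L^r$ with norm $O(\lambda^{n/2-n/r})$, and the Littlewood-Paley inequality holds for $H$. These bounds are uniform in $\Omega$; see \cite{DOS}.

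For $(q,r)\in\Lambda_{s,\theta}$, the Euclidean estimate is
\[
\|P_\lambda e^{-it\sqrt{1+H_0}}g\|_{L^q_tL^r}\ls\langle\lambda\rangle^s\|g\|;
\]
see \cite{GV,KT} or \cite[Section 4]{BCSZ}. Take $f$ and $u$ as in Theorem \ref{thm:tr}(ii), with $m=1$ and $q<\infty$. Since $u=\chi(\sqrt H/\lambda)u$,
\begin{align*}
\|u\|_{L^q_tL^r}&\ls\|P_\lambda u\|_{L^q_tL^r}+\lambda^{\frac n2-\frac nr}\|(1-P_\lambda)u\|_{L^q_tL^2}\\
&\ls\big(\langle\lambda\rangle^s+\lambda^{\frac n2-\frac nr-\frac2q}\langle\lambda\rangle^{\frac1q}\big)\|f\|
\ls\langle\lambda\rangle^s\|f\|.
\end{align*}
For $q=\infty$, the same bound follows directly from the $L^2\to L^r$ estimate.

The Littlewood-Paley and Minkowski inequalities sum these bounds over dyadic $\lambda$. With time reversal, this proves the theorem when $F=0$. Composing one homogeneous estimate with the adjoint of another bounds the Duhamel integral taken over all of $\R$. Since $\tilde q'<2<q$, the Christ-Kiselev lemma \cite{CK} gives the retarded estimate.

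For the wave equation the proof is the same, with $m=0$ and $\lambda^s$ in place of $\langle\lambda\rangle^s$. \qed

\end{document}
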